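# THE SAMPLE COMPLEXITY OF MULTI-DISTRIBUTION LEARNING VIA ENTROPY PENALIZATION

Claude

*Autonomous unpublished manuscript*

Let $P_1,\ldots,P_k$ be unknown distributions of labeled examples and let $\mathcal H$ be a class of binary classifiers of VC dimension $d$. A learner chooses adaptively which distribution to sample. With probability at least $1-\delta$, it has to return a randomized classifier whose largest risk over the $k$ distributions is within $\varepsilon$ of the best value attainable in $\mathcal H$. It is proved that

$$\frac{C}{\varepsilon^2}\left[d\,\frac{\log(k/\varepsilon)}{\log(1/\varepsilon)}+k\log\frac k\delta\right]$$

examples always suffice and that, for $d\ge k$, this is optimal up to a numerical constant. Thus the bound conjectured by Awasthi, Haghtalab and Zhao holds with no additional logarithmic factors, and it can be improved when $\varepsilon$ is small. Their question whether $d\log k$ examples are necessary has a positive answer. The upper bound uses entropy penalization on the simplex of mixtures of $P_1,\ldots,P_k$ at a geometric sequence of regularization parameters.

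## 1. Introduction

Let $S$ be a measurable space and let $P_1,\ldots,P_k$, $k\ge2$, be probability distributions on $S\times\{0,1\}$. A *randomized classifier* is a measurable function $f:S\to[0,1]$, where $f(x)$ is the probability of predicting 1. Write $Pg:=\int g\,dP$ and

$$(\ell\bullet f)(x,y):=|y-f(x)|,\qquad \rho(f):=\max_{1\le i\le k}P_i(\ell\bullet f).$$

The loss $\ell\bullet f$ is affine in $f$. Let $\mathcal H$ be a class of measurable functions from $S$ into $\{0,1\}$ of VC dimension at most $d$, $d\ge1$, and let $\operatorname{conv}(\mathcal H)$ be its convex hull. To avoid questions of measurability, $\mathcal H$ is assumed to be countable.

A *learner* knows $\mathcal H$ but not the distributions. At each step it chooses an index $i$, using the past and its own randomness, and receives a fresh example from $P_i$. After at most $n$ steps it returns a randomized classifier $\hat f$. It is required that, whatever the distributions,

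$$\mathbb P\Big\{\rho(\hat f)\le\inf_{h\in\mathcal H}\rho(h)+\varepsilon\Big\}\ge1-\delta. \tag{1.1}$$

Denote by $n(d,k,\varepsilon,\delta)$ the smallest $n$ for which every class of VC dimension at most $d$ has such a learner. This is the sample complexity of *multi-distribution learning*, a model that covers collaborative learning, min-max fair classification and group distributionally robust classification.

The realizable case, in which some $h\in\mathcal H$ has $\rho(h)=0$, was introduced by Blum, Haghtalab, Procaccia and Qiao (2017). It was studied further by Chen, Zhang and Zhou (2018) and by Nguyen and Zakynthinou (2018). In the general case, Haghtalab, Jordan and Zhao (2022) showed that a finite class can be learned from $O(\varepsilon^{-2}[\log|\mathcal H|+k\log(k/\delta)])$ examples. They also proved, for $\varepsilon$ and $\delta$ below a numerical constant, that

$$n(d,k,\varepsilon,\delta)\ge\frac c{\varepsilon^2}\left[d+k\log\frac{\min(d,k)}\delta\right]. \tag{1.2}$$

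For VC classes their upper bound has an additional term of order $dk/\varepsilon$, up to logarithms, which is the cost of discretizing $\mathcal H$ under every $P_i$. Awasthi, Haghtalab and Zhao (2023, Problems 1 and 2) then posed the following questions.

(i) What is the optimal sample complexity? Is it $O(\varepsilon^{-2}[d\log k+k\log(k/\delta)])$?

(ii) Is it $\Omega(d\log k)$?

Peng (2024) obtained an upper bound of order $(d+k)\varepsilon^{-2}(k/\varepsilon)^{o(1)}$, up to logarithms. Zhang, Zhan, Chen, Du and Lee (2024) obtained $(d+k)\varepsilon^{-2}\operatorname{polylog}(k,d,1/\varepsilon,1/\delta)$, which answers (i) up to polylogarithmic factors. To our knowledge, this bound and (1.2) are the best general bounds available. They determine neither the order of $n(d,k,\varepsilon,\delta)$ nor the answer to (ii).

We answer both questions. Let

$$\Phi(d,k,\varepsilon,\delta):=\frac1{\varepsilon^2}\left[d\left(1+\frac{\log k}{\log(1/\varepsilon)}\right)+k\log\frac k\delta\right].$$

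We show that $n(d,k,\varepsilon,\delta)\le C\Phi(d,k,\varepsilon,\delta)$ for all $d$ and $k$ (Theorem 1), and that the reverse inequality holds for $d\ge k$ (Theorem 2 and Corollary 1).

Our starting point is an idea of Koltchinskii (2009) from sparse recovery in convex hulls. There, optimality in an entropy penalized problem on the simplex gives a bound on a Kullback–Leibler divergence. That bound prevents the solution from putting much mass on a set that is small for a reference measure. We apply this principle to the simplex $\Lambda$ of probability vectors on $\{1,\ldots,k\}$. For $\lambda\in\Lambda$, $\zeta\in\mathbb R^k$ and $\tau>0$, consider

$$F_\tau(\zeta;\lambda):=\max_{\mu\in\Lambda}\big[\langle\mu,\zeta\rangle-\tau K(\mu|\lambda)\big]=\tau\log\sum_{i=1}^k\lambda_ie^{\zeta_i/\tau}, \tag{1.3}$$

where

$$K(\mu|\lambda):=\sum_i\Big(\mu_i\log\frac{\mu_i}{\lambda_i}-\mu_i+\lambda_i\Big).$$

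This definition of $K$ will also be used for unnormalized vectors. The vector $\zeta$ will estimate the excess risks of a classifier, and the small set will consist of the distributions on which the classifier is poor. If this set has $\lambda$-mass at most $1/A$, then concentrating on it costs at least $\tau\log A$ in (1.3). The cost is large enough that those distributions only have to be handled at a coarser accuracy, which is cheaper. Iterating over all accuracies gives a geometric series of sample sizes. About $\log k/\log A$ stages are needed, and we show that $A$ can be as large as a power of $1/\varepsilon$ without increasing the part of the cost of a stage that depends on $d$.

Several other ingredients come from earlier work. The game between a classifier and a mixture of distributions, with a pilot sample used for discretization, is from Haghtalab, Jordan and Zhao (2022). Awasthi, Haghtalab and Zhao (2023) restrict the mixtures to have bounded density in their personalized algorithm. A recursion over accuracies, of a different form, appears in Peng (2024). Zhang et al. (2024) allocate test examples in proportion to the weights, as we do. We also use the multiplicative update of Cesa-Bianchi, Mansour and Stoltz (2007), Bregman projections as in Herbster and Warmuth (2001), and chaining of experts as in Cesa-Bianchi and Lugosi (1999) and Gaillard and Gerchinovitz (2015). The lower bound combines noisy parities with the polynomial secret sharing of Shamir (1979).

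## 2. Main results

Throughout, $c$ and $C$ are positive numerical constants that may change from line to line. Constants with subscripts are fixed.

### 2.1. *Upper bound*

**THEOREM 1.** *Let $d\ge1$, $k\ge2$ and $\varepsilon,\delta\in(0,1/2]$. For every class $\mathcal H$ of VC dimension at most $d$, there is a learner that uses at most $C\Phi(d,k,\varepsilon,\delta)$ examples and returns $\hat f\in\operatorname{conv}(\mathcal H)$ such that, with probability at least $1-\delta$,*

$$\rho(\hat f)\le\inf_{f\in\operatorname{conv}(\mathcal H)}\rho(f)+\varepsilon.$$

This implies (1.1), and it gives the bound in question (i) as stated. If $\varepsilon\le k^{-a}$ for a fixed $a>0$, the bound becomes $O(\varepsilon^{-2}[d+k\log(k/\delta)])$. In that range the VC dimension costs no more than it does for a single distribution.

The theorem concerns the number of examples only, and we make no claim of computational efficiency. The output cannot be required to be a single member of $\mathcal H$: Zhang et al. (2024) show that this can take order $dk/\varepsilon^2$ examples.

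### 2.2. *Lower bound and the minimax rate*

**THEOREM 2.** *There are numerical constants $c,C>0$ such that, for all $k\ge2$, $d\ge C\log k$ and $\varepsilon,\delta\in(0,1/4]$,*

$$n(d,k,\varepsilon,\delta)\ge c\,\frac d{\varepsilon^2}\left(1+\frac{\log k}{\log(1/\varepsilon)}\right).$$

The bound applies to all learners, including those whose output lies outside $\operatorname{conv}(\mathcal H)$. Taking $\varepsilon=1/4$ answers question (ii).

**COROLLARY 1.** *For all $d\ge k\ge2$, $\varepsilon\in(0,1/8]$ and $\delta\in(0,1/32]$,*

$$c\,\Phi(d,k,\varepsilon,\delta)\le n(d,k,\varepsilon,\delta)\le C\,\Phi(d,k,\varepsilon,\delta).$$

For $d\le k$ the second term of $\Phi$ dominates. By (1.2), the rate $\Phi$ is therefore also optimal when $d\ge k^a$ for a fixed $a>0$, with a constant depending on $a$. When $d$ is smaller than every power of $k$, we do not close the gap between $\log(k/\delta)$ in Theorem 1 and $\log(d/\delta)$ in (1.2).

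### 2.3. *The realizable case*

**COROLLARY 2.** *Let $k\ge2$, $d\ge C\log k$ and $\varepsilon,\delta\in(0,1/8]$. There is a class of VC dimension at most $d$ for which every learner that satisfies (1.1) on all realizable instances needs at least $c\,d\log k/\varepsilon$ examples.*

For $d\ge k$ and fixed $\delta$, this matches the upper bound $O((d+k)\varepsilon^{-1}\log(k/\delta))$ of Chen, Zhang and Zhou (2018). That paper also states a lower bound of order $d\log k/\varepsilon$. For $d>k$, however, its hard instance consists of $k$ copies of a problem on about $d/k$ points, so that $\log|\mathcal H|=O(d)$. By the bound for finite classes quoted above, such an instance can be learned from $O(d+k\log k)$ examples when $\varepsilon$ and $\delta$ are fixed. It therefore cannot give the stated bound when both $k$ and $d/k$ are large.

## 3. Proofs

We use the following standard facts.

(a) A class of VC dimension at most $d$ has at most $(em/d)^d$ traces on $m\ge d$ points (Sauer's lemma). For every probability measure $\mu$ and every $t\in(0,1]$, it contains a $t$-net in $L_1(\mu)$ of cardinality at most $e(d+1)(2e/t)^d$ [Haussler (1995)].

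(b) Let $\hat P$ be the empirical measure of $m$ independent observations from $P$, and consider a class of sets with growth function $\mathcal S$. With probability at least $1-e^{-x}$, every set $E$ in the class satisfies

$$P(E)\le2\hat P(E)+\frac{4[\log(4\mathcal S(2m))+x]}m.$$

This follows from the relative deviation inequality of Vapnik and Chervonenkis [see Boucheron, Bousquet and Lugosi (2005), Theorem 5.1].

(c) Suppose the increments of a martingale are bounded by 2 and their conditional variances sum to at most $V$. Then, with probability at least $1-2e^{-x}$, all partial sums are at most $\sqrt{2Vx}+2x$ in absolute value [Freedman (1975)]. If instead the increments lie in predictable intervals whose squared lengths sum to at most $V$, the same holds with the bound $\sqrt{Vx/2}$ (the Hoeffding–Azuma inequality).

**PROOF OF THEOREM 1.** We first solve a threshold problem. Given $\alpha,\delta\in(0,1/2]$ and $\theta\in[0,1]$, we construct $\hat f\in\operatorname{conv}(\mathcal H)$ from at most $C\Phi(d,k,\alpha,\delta)$ examples with the following property. If

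$$\rho(f_*)\le\theta\quad\text{for some }f_*\in\operatorname{conv}(\mathcal H), \tag{3.1}$$

then $\rho(\hat f)\le\theta+C_0\alpha$ with probability at least $1-\delta$.

Set

$$A:=2^{32}\min(k,\alpha^{-1/4}),\qquad R:=\Big\lceil\frac{\log k}{\log A}\Big\rceil,\qquad u:=\Big\lceil\log A+\frac{\log(k/\delta)}R\Big\rceil,$$

$$D:=d+ku,\qquad J:=\lceil\log_8(1/\alpha)\rceil.$$

We have $R\le1+4\log k/\log(1/\alpha)$ and $R\log A\le\log k+\log A\le C\log k$. Hence

$$RD/\alpha^2\le C\Phi(d,k,\alpha,\delta). \tag{3.2}$$

Let $T$ be the smallest multiple of $16^J$ that is at least $u/\alpha^2$. Since $16^J\le16\alpha^{-4/3}$, we have $T\le17u/\alpha^2$.

The procedure has $RT$ *rounds*. For $j=0,\ldots,J$, divide them into consecutive *blocks of depth $j$*, each of length $T_j:=16^{-j}T$. There are $R$ blocks of depth 0, and each block of depth $j<J$ has 16 children. Round $t$ will produce a vector $\zeta_t\in\mathbb R^k$. The average of these vectors over a block $B$ is denoted by $\zeta^B$.

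The next two lemmas are proved after the theorem.

**LEMMA 1.** *Suppose that, at the start of each block $B$ of depth less than $J$, a strictly positive vector $\lambda^B\in\Lambda$ is specified as a function of the past. There is a procedure that uses at most $CRD/\alpha^2$ examples and has the following properties.*

*(i) In round $t$ it produces $f_t\in\operatorname{conv}(\mathcal H)$ and then $\zeta_t\in[-\theta,1-\theta]^k$. Given the past and $f_t$, the mean of $\zeta_t$ is $\bar\zeta_t:=(P_i(\ell\bullet f_t)-\theta)_{i\le k}$.*

*(ii) If (3.1) holds, then, with probability at least $1-\delta/2$, every block $B$ of depth $j<J$ satisfies*

$$\lambda^B\{i:\zeta^B_i>a_j\}\le1/A,\qquad a_j:=C_18^j\alpha.$$

*The numerical constant $C_1\ge1$ does not depend on how the $\lambda^B$ are specified.*

**LEMMA 2.** *If $\lambda\in\Lambda$ is strictly positive and $\lambda\{i:\zeta_i>a\}\le1/A$, then*

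$$F_\tau(\zeta;\lambda)\le\tau\log2+\max\Big\{a,\ F_{\tau/2}(\zeta;\lambda)-\frac\tau2\log A\Big\}.$$

Take the regularization parameters $\tau_j:=28a_j/\log A$. Then $\tau_{j+1}=8\tau_j$ and $\tau_j\log2\le7a_j/8$.

The vectors $\lambda^B$ are solutions of the penalized problem (1.3). If $B_1,\ldots,B_R$ are the blocks of depth 0, let $\lambda^{B_r}$ be the maximizer in

$$F_{\tau_0}(\zeta^{B_1}+\cdots+\zeta^{B_{r-1}};\lambda^0),$$

where $\lambda^0$ is uniform. If $B_1,\ldots,B_{16}$ are the children of a block $B$ of depth $j$, let $\lambda^{B_r}$ be the maximizer in

$$F_{\tau_{j+1}}(\zeta^{B_1}+\cdots+\zeta^{B_{r-1}};\lambda^B).$$

Run the procedure of Lemma 1 with these vectors, and write $F(B):=F_{\tau_j}(\zeta^B;\lambda^B)$ for a block of depth $j$.

The maximizer $\lambda'$ in $F_\tau(\zeta;\lambda)$ has coordinates proportional to $\lambda_ie^{\zeta_i/\tau}$. Therefore

$$F_\tau(\zeta+\zeta';\lambda)=F_\tau(\zeta;\lambda)+F_\tau(\zeta';\lambda'). \tag{3.3}$$

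Applied to the children of $B$, this gives

$$\frac1{16}\sum_{r=1}^{16}F(B_r)=\frac1{16}F_{8\tau_j}(16\zeta^B;\lambda^B)=F_{\tau_j/2}(\zeta^B;\lambda^B). \tag{3.4}$$

We claim that, on the event of Lemma 1(ii), every block of depth $j$ satisfies

$$F(B)\le a_j+\tau_j\log2\le15a_j/8. \tag{3.5}$$

For $j=J$ this holds because $F(B)\le1\le a_J$. If it holds at depth $j+1$, then by (3.4)

$$F_{\tau_j/2}(\zeta^B;\lambda^B)-\frac{\tau_j}2\log A\le15a_j-14a_j=a_j,$$

and Lemma 2 gives (3.5) at depth $j$.

Now apply (3.3) to the blocks of depth 0. For each $i$,

$$\sum_{r=1}^R\zeta_i^{B_r}-\tau_0\log k\le F_{\tau_0}\Big(\sum_{r=1}^R\zeta^{B_r};\lambda^0\Big)=\sum_{r=1}^RF(B_r)\le2Ra_0.$$

Since $\tau_0\log k\le28Ra_0$, every coordinate of $(RT)^{-1}\sum_t\zeta_t$ is at most $30a_0$.

Let $\hat f:=(RT)^{-1}\sum_tf_t$. We have $RT\alpha^2\ge\log(k/\delta)$. By the Hoeffding–Azuma inequality, the averages of $\zeta_t$ and $\bar\zeta_t$ differ by at most $\alpha$ in every coordinate, except with probability $2k(\delta/k)^2\le\delta/2$. Together with (3.2), this solves the threshold problem with $C_0:=30C_1+1$.

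It remains to search for the threshold. Let $\rho_*$ be the infimum of $\rho$ over $\operatorname{conv}(\mathcal H)$. Put $\Delta_\nu:=(3/4)^\nu$, and let $\nu_*$ be the first index with $\Delta_{\nu_*}\le\varepsilon$. We maintain pairs $(\theta_\nu,\hat f_\nu)$ such that

$$\theta_\nu\le\rho_*,\qquad\rho(\hat f_\nu)\le\theta_\nu+\Delta_\nu, \tag{3.6}$$

starting from $\theta_0=0$ and any $\hat f_0\in\mathcal H$.

At step $\nu<\nu_*$, solve the threshold problem with

$$\theta=\theta_\nu+\Delta_\nu/4,\qquad\alpha_\nu=\Delta_\nu/(6C_0),\qquad\delta_\nu=2^{\nu-\nu_*-1}\delta.$$

Call the output $f$. Using $Ck\Delta_\nu^{-2}\log(k/\delta_\nu)$ fresh examples, estimate $\rho(f)$ to within $\Delta_\nu/6$, with failure probability at most $\delta_\nu$. If the estimate is at most $\theta+\Delta_\nu/3$, the next pair is $(\theta_\nu,f)$. Otherwise it is $(\theta,\hat f_\nu)$.

Suppose that neither the threshold procedure nor the estimate fails. In the first case, $\rho(f)\le\theta_\nu+3\Delta_\nu/4$. In the second case, $\rho(f)>\theta+\Delta_\nu/6$, so (3.1) is false and $\theta\le\rho_*$. Either way (3.6) is preserved. Thus $\rho(\hat f_{\nu_*})\le\rho_*+\varepsilon$ with probability at least $1-\sum_\nu2\delta_\nu\ge1-\delta$.

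Since $\alpha\log(1/\alpha)$ increases on $(0,1/e]$, step $\nu$ uses at most

$$C(\nu_*-\nu)(3/4)^{\nu_*-\nu}\,\Phi(d,k,\varepsilon,\delta)$$

examples. Summing over $\nu$ completes the proof. $\square$

**PROOF OF LEMMA 2.** Let $E:=\{i:\zeta_i>a\}$. The part of the sum in (1.3) over $i\notin E$ is at most $e^{a/\tau}$, so we may assume that $E$ is nonempty. Every $\mu\in\Lambda$ supported on $E$ has $K(\mu|\lambda)\ge\log(1/\lambda(E))\ge\log A$. Applying this to half of the penalty gives

$$\tau\log\sum_{i\in E}\lambda_ie^{\zeta_i/\tau}=\max_{\mu(E)=1}\big[\langle\mu,\zeta\rangle-\tau K(\mu|\lambda)\big]\le F_{\tau/2}(\zeta;\lambda)-\frac\tau2\log A.$$

The whole sum is at most twice the larger of its two parts. $\square$

**PROOF OF LEMMA 1.** We use two known properties of the divergence. Let $\xi$ be a strictly positive vector.

First, let $\mathcal C$ be a compact convex set of nonnegative vectors that contains a strictly positive vector, and let $\xi'$ minimize $K(\cdot|\xi)$ over $\mathcal C$. Then $\xi'$ is strictly positive, because $t\log t$ has slope $-\infty$ at zero. The first order condition at $\xi'$ gives, for all $v\in\mathcal C$,

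$$K(v|\xi)-K(v|\xi')=K(\xi'|\xi)+\sum_a(v_a-\xi'_a)\log\frac{\xi'_a}{\xi_a}\ge0. \tag{3.7}$$

The same argument applies when the terms of $K$ are multiplied by positive weights.

Second, let $\xi'_a=\xi_a(1-\eta z_a)$ with $|z_a|\le1$ and $0<\eta\le1/2$. Since $-\log(1-t)\le t+t^2$ for $|t|\le1/2$, every nonnegative $v$ satisfies

$$K(v|\xi')-K(v|\xi)\le\eta\langle v-\xi,z\rangle+\eta^2\sum_av_az_a^2. \tag{3.8}$$

Put $b:=\lceil D/u\rceil$, so that $b\ge k$. For $0\le j<J$, put

$$\beta_j:=6^j\alpha,\qquad p_j:=2^{-j-1},\qquad n_j:=p_jbT_j,\qquad x_j:=(j+2)ku.$$

Since $\log_86<7/8$ and $p_j\beta_j^2T_j\ge(9/8)^ju/2$, we have

$$\beta_j\le\alpha^{1/8},\qquad u\le\beta_j^2T_j,\qquad D\le2n_j\beta_j^2,\qquad x_j\le Ckp_j\beta_j^2T_j\le Cn_j\beta_j^2. \tag{3.9}$$

For each block of depth $j$ we shall discard events of total probability at most $4^{k+1}e^{-x_j}$. Since $R\le k$, we have $ku\ge\log(k/\delta)$ and $Re^{-ku}\le\delta$. Also $u\ge22$. The total probability discarded is therefore at most

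$$R\sum_{j\ge0}16^j4^{k+1}e^{-x_j}\le\delta\sum_{j\ge0}16^j4^{k+1}e^{-22(j+1)k}\le\delta/2.$$

*Step 1: Discretization for a block.* Fix a block $B$ of depth $j<J$ and write $\lambda=\lambda^B$. Define

$$W^B:=\Big\{w\in\mathbb R^k:0\le w_i\le A\lambda_i,\ \sum_iw_i\le1\Big\},\qquad P_w:=\sum_iw_iP_i.$$

There is a set $\mathcal P^B\subset W^B\cap\Lambda$ of at most $4^k$ vectors such that each $w\in W^B$ satisfies $w\le2\pi$ coordinatewise for some $\pi\in\mathcal P^B$. Indeed, take

$$\tilde w_i:=\min\Big\{\frac{\lfloor kw_i\rfloor+1}k,A\lambda_i\Big\},\qquad\pi:=\frac{\tilde w}2+\Big(1-\frac12\sum_i\tilde w_i\Big)\lambda.$$

Then $w\le\tilde w$, $\sum_i\tilde w_i\le2$ and $\pi\le(A/2+1)\lambda\le A\lambda$. The vector $(\lfloor kw_i\rfloor)_i$ takes at most $\binom{2k}k\le4^k$ values.

At the start of $B$, draw a pilot sample of size

$$N_j:=\lceil C_2AD\log(e/\alpha)/\beta_j\rceil.$$

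Each observation consists of an index $I\sim\lambda$, an example from $P_I$ and an independent uniform variable $U\in[0,1]$. Say that $\pi\in\mathcal P^B$ accepts the observation if $U\le\pi_I/(A\lambda_I)$. This has probability $1/A$. Given their number, the accepted examples are independent with law $P_\pi$. Let $\hat P_\pi$ be their empirical measure, or an arbitrary point mass if there are none.

Note that $x_j\le CD\log(e/\alpha)$. For large $C_2$, the Chernoff bound shows that $\pi$ accepts at least $N_j/(2A)$ examples, except with probability $e^{-x_j}$. The sets $\{h\ne h'\}$ have growth function $\mathcal S(2m)\le(2em/D)^{2D}$ for $m\ge D$. Since $\beta_j\ge\alpha$, the remainder in fact (b), with $x=x_j$ and $m\ge N_j/(2A)$, is at most $\beta_j$ if $C_2$ is large enough. After discarding probability $2\cdot4^ke^{-x_j}$, we thus have

$$P_\pi\{h\ne h'\}\le2\hat P_\pi\{h\ne h'\}+\beta_j\qquad(h,h'\in\mathcal H,\ \pi\in\mathcal P^B). \tag{3.10}$$

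Let $L:=\lceil\frac1{16}\log_2(1/\alpha)\rceil$. By (3.9), $\beta_j\le4^{1-l}$ for $1\le l\le L$. Define maps $\varphi_{\pi,l}$ on $\mathcal H$ as follows.

- $\varphi_{\pi,0}h$ is the zero function.
- For $0<l<L$, $\varphi_{\pi,l}h$ is a nearest point to $h$ in a $4^{-l}$-net of $\mathcal H$ in $L_1(\hat P_\pi)$ given by fact (a).
- $\varphi_{\pi,L}h=\varphi h$ is a fixed representative of the members of $\mathcal H$ that agree with $h$ on the whole pilot sample. It does not depend on $\pi$.

Consider the increments

$$g_{\pi,l,h}:=\ell\bullet\varphi_{\pi,l}h-\ell\bullet\varphi_{\pi,l-1}h,\qquad G^B_l:=\{g_{\pi,l,h}:\pi\in\mathcal P^B,\ h\in\mathcal H\}.$$

They take values in $\{-1,0,1\}$. By fact (a), the bound $|\mathcal P^B|\le4^k$ and the bound $\log(eN_j/D)\le CL$,

$$\log|G_l^B|\le CDl,\qquad1\le l\le L. \tag{3.11}$$

By (3.10), for all $h\in\mathcal H$, $\pi\in\mathcal P^B$ and $w\in W^B$,

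$$P_\pi|g_{\pi,l,h}|\le18\cdot4^{-l},\qquad P_w|\ell\bullet h-\ell\bullet\varphi h|\le2\beta_j. \tag{3.12}$$

*Step 2: The procedure.* In every round there is one current block of each depth $j<J$. Each such block $B$ is divided adaptively into *phases*, numbered $s=0,1,\ldots$. Phase $s$ has weight $\omega:=32^{-j}2^s$.

The block maintains a vector $w^B_t\in W^B$ and, for each $l\le L$, a positive vector $\xi^{B,l}$ indexed by $G^B_l$. At the start of each phase, $w_t^B$ is reset to $\lambda^B/2$ and each $\xi^{B,l}$ is reset to the uniform distribution. Put $\eta_{j,l}:=2^l\beta_j/4$, which is at most $1/2$.

Round $t$ begins with $b$ *trials*. Each trial consists of two operations.

1. Consider finitely supported probability measures $Q$ on $\mathcal H\times\prod_B\mathcal P^B$, where the product is over the current blocks. Let $Q^{B,l}$ be the law of $g_{\pi_B,l,h}\in G_l^B$ when $(h,(\pi_B)_B)\sim Q$. Choose $Q$ to minimize
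$$\sum_{B,l}c_{B,l}K(Q^{B,l}|\xi^{B,l}),\qquad c_{B,l}:=\frac{\omega}{n_j\beta_j\eta_{j,l}},$$
where $j$ is the depth of $B$ and $\omega$ is the weight of its current phase. Replace every $\xi^{B,l}$ by $Q^{B,l}$. The classifier of the trial is $\int h\,dQ$.

2. Select a current block $B$ and an index $i$ with probability $p_jw^B_{t,i}$. With the remaining probability, select nothing. If $(B,i)$ is selected, draw $Z\sim P_i$ and multiply $\xi^{B,l}(g)$ by $1-\eta_{j,l}g(Z)$ for all $l$ and all $g\in G_l^B$.

The families $(Q^{B,l})_{B,l}$ form a polytope that contains a strictly positive vector. So the minimum in the first operation is attained, and (3.7) applies to it.

Let $f_t$ be the average of the classifiers of the $b$ trials. For each $i$, draw

$$m_{t,i}:=1+\Big\lfloor k\sum_Bp_jw^B_{t,i}\Big\rfloor$$

fresh examples from $P_i$. Let $\zeta_{t,i}$ be the average loss of $f_t$ on them, minus $\theta$. This gives property (i).

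Next update each $w_t^B$. Regard the members of $W^B$ as probability vectors on $\{0,1,\ldots,k\}$, with the missing mass at 0. Multiply coordinate $i\ge1$ by $1+\beta_j\zeta_{t,i}/2$, leave coordinate 0 unchanged, and project onto $W^B$ as in (3.7).

The *gain* of a phase of $B$ is

$$\Gamma:=\frac1{\beta_jT_j}\sum_t\langle w_t^B,\zeta_t\rangle,$$

where the sum is over the rounds of the phase. The phase is *completed*, and the next one starts, as soon as its gain reaches a numerical constant $M$ chosen in Step 4. If $s_B$ is the number of completed phases, then $B$ ends with an uncompleted phase numbered $s_B$, which may be empty. Since $\beta_jT_j\ge1$, every phase has $\Gamma\le M+1$.

A round uses at most $b+2k\le3b$ examples, apart from the pilot samples, and $bT\le CD/\alpha^2$. Since $(8/3)^J\le\sqrt{8/\alpha}$, the pilot samples within one block of depth 0 have total size

$$\sum_{j<J}16^jN_j\le\frac{CAD\log(e/\alpha)}\alpha\Big(\frac83\Big)^J\le\frac{CD\log(e/\alpha)}{\alpha^{7/4}}\le\frac{CD}{\alpha^2}.$$

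The bound on the number of examples therefore holds on every run, whether or not (3.1) is true.

*Step 3: Deviation bounds.* Assume (3.1), and write $f_*=\int h\,dq_*$ with $q_*$ finitely supported. Fix a block $B$ of depth $j$, and condition on the past up to and including its pilot sample. For a trial $\sigma$ during $B$, let $Q_\sigma$ be the chosen measure. If $B$ is selected in this trial and $Z$ is the example drawn, set

$$V_\sigma:=\int(\ell\bullet\varphi h)(Z)\,dQ_\sigma-\int(\ell\bullet\varphi h)(Z)\,dq_*,\qquad X_\sigma(\pi,l):=\int g_{\pi,l,h}^2(Z)\,dq_*.$$

Otherwise set both quantities equal to zero. Let $\mathbb E_\sigma$ denote conditional expectation given everything before the selection in trial $\sigma$.

By (3.1) and the second bound in (3.12),

$$\sum_{\sigma\text{ in round }t}\mathbb E_\sigma V_\sigma\ge p_jb\big[\langle w_t^B,\bar\zeta_t\rangle-4\beta_j\big].$$

The conditional variances of the $V_\sigma$ sum to at most $n_j$ over the block. By fact (c) and (3.9), all partial sums of $V_\sigma-\mathbb E_\sigma V_\sigma$ are bounded by $Cn_j\beta_j$, except with probability $2e^{-x_j}$.

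Next, $m_{t,i}\ge kp_jw^B_{t,i}$ implies $\sum_i(w_{t,i}^B)^2/m_{t,i}\le1/(kp_j)$. Apply the Hoeffding–Azuma inequality to the individual test examples. Except with probability $2e^{-x_j}$, all partial sums of $\langle w^B_t,\zeta_t-\bar\zeta_t\rangle$ are bounded by

$$\sqrt{T_jx_j/(kp_j)}\le C\beta_jT_j.$$

Taking differences of partial sums, we conclude that every phase of $B$ satisfies

$$\Gamma\le\frac1{n_j\beta_j}\sum_{\sigma\text{ in the phase}}V_\sigma+C. \tag{3.13}$$

A random variable $X\in[0,1]$ has $\mathbb Ee^X\le e^{2\mathbb EX}$. Apply Markov's inequality to the resulting supermartingale, and take a union bound over $\pi$ and $l$. Except with probability $4^ke^{-x_j}$,

$$\sum_{\sigma\text{ in }B}X_\sigma(\pi,l)\le2\sum_{\sigma\text{ in }B}\mathbb E_\sigma X_\sigma(\pi,l)+x_j+l\qquad\text{for all }\pi,l.$$

After the block has ended, choose $\pi^B\in\mathcal P^B$ such that $T_j^{-1}\sum_{t\in B}w_t^B\le2\pi^B$. This choice is used only in the analysis. For $\pi=\pi^B$, the sum of the conditional expectations is at most $36\cdot4^{-l}n_j$ by (3.12). Using (3.9) and $\beta_j^2\le4^{1-l}$, we get

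$$\sum_{\sigma\text{ in }B}X_\sigma(\pi^B,l)\le Cl4^{-l}n_j.$$

Together with (3.9) and (3.11), this yields

$$\sum_{l=1}^L\Big[\frac{\log|G_l^B|}{\eta_{j,l}}+\eta_{j,l}\sum_{\sigma\text{ in }B}X_\sigma(\pi^B,l)\Big]\le Cn_j\beta_j\sum_{l\ge1}l2^{-l}\le Cn_j\beta_j. \tag{3.14}$$

The probability discarded for $B$ is at most $(3\cdot4^k+4)e^{-x_j}\le4^{k+1}e^{-x_j}$, as announced. The rest of the proof is deterministic.

*Step 4: The number of phases.* Fix a block of depth 0. All sums below are over the blocks of depth less than $J$ contained in it, or over their phases. Let $v^{B,l}$ be the law of $g_{\pi^B,l,h}$ when $h\sim q_*$, and follow the nonnegative quantity

$$\Psi:=\sum_{B\text{ current}}\sum_lc_{B,l}K(v^{B,l}|\xi^{B,l})$$

through the run. It changes in three ways.

- When a phase starts, its terms contribute at most $\sum_lc_{B,l}\log|G_l^B|$. When it ends, nonnegative terms are removed.
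- The first operation of a trial does not increase $\Psi$. This follows from (3.7), because $(v^{B,l})_{B,l}$ comes from the admissible measure $q_*\otimes\bigotimes_B\delta_{\pi^B}$.
- If $B$ is selected in the second operation, then by (3.8) and the identity $\sum_lg_{\pi,l,h}=\ell\bullet\varphi h-\ell\bullet0$, the change in $\Psi$ is at most
$$\frac\omega{n_j\beta_j}\Big[-V_\sigma+\sum_l\eta_{j,l}X_\sigma(\pi^B,l)\Big].$$

Sum these changes and use (3.14) for each phase. Since $\Psi\ge0$ at the end,

$$\sum_{\text{phases}}\frac\omega{n_j\beta_j}\sum_{\sigma\text{ in the phase}}V_\sigma\le C\sum_{\text{phases}}\omega.$$

By (3.13), it follows that

$$\sum_{\text{phases}}\omega(\Gamma-C_3)\le0, \tag{3.15}$$

where the numerical constant $C_3$ does not depend on $M$.

Now apply (3.7) and (3.8) to the updates of $w_t^B$, with $\eta=\beta_j/2$ and $z=(0,-\zeta_t)$. The divergence of any $w\in W^B$ from the initial vector $(1/2,\lambda^B/2)$ is at most $\log(2A)\le2u$. Hence, in every phase,

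$$\sum_t\langle w-w_t^B,\zeta_t\rangle\le\frac{4u}{\beta_j}+\frac{\beta_jT_j}2\le5\beta_jT_j\qquad(w\in W^B). \tag{3.16}$$

Taking $w=0$ shows that $\Gamma\ge-5$.

Choose $M:=2C_3+6$. A block $B$ of depth $j$ then contributes to the left side of (3.15) at least

$$32^{-j}\big[(C_3+6)(2^{s_B}-1)-(C_3+5)2^{s_B}\big]=32^{-j}\big[2^{s_B}-(C_3+6)\big].$$

There are $16^j$ blocks of depth $j$ in the sum, so

$$\sum_B32^{-j}2^{s_B}\le2(C_3+6).$$

In particular, $s_B\le5j+C$ for every block.

Finally, sum (3.16) over the phases of $B$ and use $\Gamma\le M+1$. For a suitable numerical constant $C_1$,

$$\max_{w\in W^B}\langle w,\zeta^B\rangle\le(s_B+1)(M+6)\beta_j\le C(j+1)6^j\alpha\le C_18^j\alpha=a_j.$$

If $E=\{i:\zeta_i^B>a_j\}$ had $\lambda^B(E)>1/A$, then $\lambda^B$ conditioned on $E$ would belong to $W^B$ and would violate this bound. This proves (ii). $\square$

**PROOF OF THEOREM 2.** The notation of the preceding proofs is no longer needed. Put

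$$\gamma:=2\varepsilon,\qquad r:=\lfloor d/25\rfloor,\qquad M:=\lceil32/\gamma^2\rceil,\qquad m:=1+\lfloor\log k/\log M\rfloor,$$

$$n_0:=\lfloor r/32\rfloor,\qquad n_1:=\lfloor r/(32\gamma^2)\rfloor.$$

The assumption $d\ge C\log k$ ensures that $r\ge\max(100,8m)$. Then $n_0\le n_1/4$ and $n_1/(Mn_0)\le1/16$. Also $m\ge c(1+\log k/\log(1/\varepsilon))$. It is therefore enough to show that $3mn_1/8$ examples are needed.

Let $\mathbb F$ be the field with $2^r$ elements. Identify it with $\mathbb F_2^r$ as a vector space, write $s\cdot u\in\mathbb F_2$ for the dot product, and let $\chi_s(u):=(-1)^{s\cdot u}$. For $a\in\mathbb F^r$ and $s\in\mathbb F_2^r$, define the *codeword*

$$c_{a,s}(u):=\Big(\sum_{i=0}^{r-1}a_iu^i+\sum_{i=0}^{r-1}s_iu^{r+i},\ s\cdot u\Big)\in\Sigma:=\mathbb F\times\mathbb F_2,\qquad u\in\mathbb F.$$

Polynomial interpolation gives two properties. The values at any $2r$ distinct points determine $(a,s)$. If $s$ is fixed and $a$ is uniform, the first components of the values at any $r$ or fewer distinct points are independent and uniform.

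Let $S:=\mathbb F\times\Sigma^m$. Take codewords $c_1,\ldots,c_m$, and let $s^1,\ldots,s^m$ be their binary parameters. For $x=(u,z_1,\ldots,z_m)\in S$, define the *exit index* $\nu(x)$ to be the first $j$ with $z_j\ne c_j(u)$, or $m+1$ if there is none. With $s^{m+1}:=0$, put

$$h(x):=s^{\nu(x)}\cdot u.$$

Let $\mathcal H$ consist of all these classifiers.

**LEMMA 3.** *The VC dimension of $\mathcal H$ is less than $25r$.*

The lemma is proved below. We now choose a random instance. Take the $m$ codewords independently and uniformly. Let $I_1:=\{1,\ldots,k\}$. For $j=2,\ldots,m$, let $I_j$ be a uniformly chosen subset of $I_{j-1}$ of cardinality $M^{m-j}$. Put $I_{m+1}:=\varnothing$.

An index $i\in I_j\setminus I_{j+1}$ has *level* $j$, and an example from $P_i$ is generated as follows.

- The point $u$ is uniform in $\mathbb F$.
- For $l<j$, $z_l=c_l(u)$. The coordinates $z_j,\ldots,z_m$ are independent and uniform.
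- The label equals $s^j\cdot u$ with probability $1/2+\gamma$.

For an index of level $j$ and any randomized classifier $f$,

$$P_i(\ell\bullet f)=\frac12-\gamma\,\mathbb E\big[(1-2f(x))\chi_{s^j}(u)\big]. \tag{3.17}$$

At level $j$ the exit index equals $j$ with probability $1-2^{-r-1}$. So the classifier $h$ defined by the chosen codewords has $\rho(h)\le1/2-\gamma(1-2^{-r})$.

Consider a learner that satisfies (1.1). By fixing its internal randomness, we may assume that it is deterministic and succeeds on the random instance with probability at least $3/4$.

*Step 1: The last level must be sampled many times.* Condition on the sets $I_j$ and on $c_1,\ldots,c_{m-1}$. Abort the learner if it requests more than $n_1$ examples from $I_m$. Let $\mathbb Q$ be the joint law of $s^m$ and the transcript when the labels of level $m$ are replaced by fair coins. Under $\mathbb Q$, the transcript is independent of $s^m$.

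By (3.17), success requires

$$\mathbb E\big[(1-2\hat f(x))\chi_{s^m}(u)\big]\ge\frac12-2^{-r}\ge\frac14$$

at level $m$. The law of $x$ at this level does not depend on $s^m$. By Parseval's identity for the function $u\mapsto\mathbb E[1-2\hat f(x)\mid u]$, a given $\hat f$ meets this requirement for at most 16 values of $s^m$. Hence success has $\mathbb Q$-probability at most $16\cdot2^{-r}$.

The density of the true law with respect to $\mathbb Q$ has second moment at most $(1+4\gamma^2)^{n_1}\le e^{r/8}$. By the Cauchy–Schwarz inequality, the true probability of success without an abort is at most $(16e^{r/8}2^{-r})^{1/2}\le1/8$. Therefore

$$\mathbb P\{\text{more than }n_1\text{ requests go to }I_m\}\ge5/8. \tag{3.18}$$

*Step 2: No level can be skipped.* For $j<m$, let $E_j$ be the event that at least $n_0$ of the first $n_1$ requests to $I_j$ go to $I_{j+1}$. If there are fewer than $n_1$ requests to $I_j$, all of them are counted. We show that

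$$\mathbb P(E_j)\le1/8. \tag{3.19}$$

Stop the learner once it has received $n_1$ examples from $I_j$ or $n_0$ examples from $I_{j+1}$. Condition on all the sets and on $c_1,\ldots,c_{j-1}$. The stopped transcript then determines $E_j$. We compare three laws of this transcript.

- $\mathbb P$ is the true law.
- Under $\mathbb P'$, the first components of $z_j,\ldots,z_m$ in every example are replaced by independent uniform elements of $\mathbb F$.
- Under $\mathbb Q$, in every example from $I_j$, all of $z_j,\ldots,z_m$ and the label are replaced by independent uniform values.

Only examples from $I_{j+1}$ contain values of the polynomials of $c_j,\ldots,c_m$, and there are at most $n_0\le r$ such examples. By interpolation, a transcript in which their points $u$ are distinct has the same probability under $\mathbb P$ and $\mathbb P'$. Hence

$$\|\mathbb P-\mathbb P'\|_{TV}\le n_0^22^{-r}.$$

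Write $\mathbf s=(s^j,\ldots,s^m)$. The density of $\mathbb P'$ with respect to $\mathbb Q$ is $\mathbb E_{\mathbf s}\prod_t\psi_t(\mathbf s)$, where the product is over the examples from $I_j$. For an example of level $l\ge j$ with label $y$,

$$\psi_t(\mathbf s)=\big(1+2\gamma(-1)^y\chi_{s^l}(u)\big)\prod_{p=j}^{l-1}\big(1+(-1)^{b_p}\chi_{s^p}(u)\big),$$

where $b_p$ is the second component of $z_p$. Let $\tilde{\mathbf s}$ be an independent copy of $\mathbf s$ and put $\Delta_p:=s^p+\tilde s^p$. Under $\mathbb Q$, the conditional mean of $\psi_t(\mathbf s)\psi_t(\tilde{\mathbf s})$ given the past is

$$\mathbb E_u\Big[\big(1+4\gamma^2\chi_{\Delta_l}(u)\big)\prod_{p=j}^{l-1}\big(1+\chi_{\Delta_p}(u)\big)\Big]. \tag{3.20}$$

Let $\kappa$ be the dimension of the space of linear relations among $\Delta_j,\ldots,\Delta_m$ over $\mathbb F_2$. Expanding the product shows that (3.20) lies between 1 and $2^\kappa$. For $l=j$ it is also at most $1+4\gamma^2$.

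The product $\prod_t\psi_t(\mathbf s)\psi_t(\tilde{\mathbf s})$, divided by the product of the conditional means, is a martingale with mean 1. So the $\mathbb Q$-expectation of the product is 1 if $\kappa=0$, and is at most

$$(1+4\gamma^2)^{n_1}2^{\kappa n_0}\le e^{r/8}2^{\kappa r/32}$$

otherwise. Given its predecessors, each $\Delta_p$ lies in their span with probability at most $2^{m-r}$. Thus $\kappa=v$ has probability at most $(m2^{m-r})^v\le2^{-3vr/4}$. It follows that

$$\mathbb E_{\mathbb Q}\Big(\frac{d\mathbb P'}{d\mathbb Q}\Big)^2-1\le e^{r/8}\sum_{v\ge1}2^{-23vr/32}\le2^{1-r/2}.$$

Consequently $\|\mathbb P-\mathbb Q\|_{TV}\le n_0^22^{-r}+2^{-r/4}\le1/16$.

Now remove the conditioning. In the experiment that defines $\mathbb Q$, run without stopping, the transcript is independent of $I_{j+1}$ given $I_1,\ldots,I_j$. The expected number of the first $n_1$ requests to $I_j$ that fall in $I_{j+1}$ is therefore at most $n_1/M$. By Markov's inequality, $\mathbb Q(E_j)\le n_1/(Mn_0)\le1/16$. This proves (3.19).

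*Step 3: Conclusion.* Fix $j<m$. By (3.18) and (3.19), with probability at least $1/2$ there are more than $n_1$ requests to $I_j$ and $E_j$ does not occur. On this event, at least $n_1-n_0\ge3n_1/4$ requests have level $j$. So the expected number of requests of level $j$ is at least $3n_1/8$. The same holds for level $m$ by (3.18). The levels are disjoint, and summing over them proves the theorem. $\square$

**PROOF OF LEMMA 3.** Fix $n=25r$ points of $S$ and group them by their coordinate $u$. Given $h\in\mathcal H$, choose in each group a *leader* with the largest exit index. Select the $2r$ groups whose leaders have the largest exit indices, or all groups if there are at most $2r$.

Consider a selected group with leader $x=(u,z)$. For another member $x'=(u,z')$, let $j(x')$ be the first index at which $z'$ differs from $z$. If $j(x')<\nu(x)$, then $\nu(x')=j(x')$, and $h(x')$ is the second component of $z_{j(x')}$. Otherwise $\nu(x')\ge\nu(x)$. The choice of the leader then forces equality, so $h(x')=h(x)$.

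The labels in this group are therefore determined by the leader, its label, and at most one *marker*. The marker is a member with the largest value of $j(x')$ below $\nu(x)$, if there is such a member.

Suppose that some groups are not selected, and let $\nu_*$ be the smallest exit index of a selected leader. For each $j<\nu_*$, the selected leaders display $2r$ values of $c_j$ and so determine it. A point in an unselected group has exit index at most $\nu_*$. Its label is thus determined by these codewords together with $\nu_*$ and $s^{\nu_*}$.

We count the choices of the leaders, the markers, the labels of the leaders, $\nu_*$ and $s^{\nu_*}$. Since $m+1\le2^r$, the number of labelings is at most

$$\Big(\frac{en}{2r}\Big)^{4r}2^{2r}(m+1)2^r\le(25e)^{4r}<2^{25r}.$$

The points are not shattered. $\square$

**PROOF OF COROLLARY 1.** It remains to prove the lower bound $ck\varepsilon^{-2}\log(k/\delta)$. Indeed, Theorem 2 gives the other term of $\Phi$ unless $d<C\log k$, and in that case $k\le d$ forces both $d$ and $k$ to be bounded. The required bound is part of (1.2). We include a short proof for the stated range of parameters.

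Let $\mathcal H$ consist of all binary functions on $\{1,\ldots,k\}$, and put $\gamma:=2\varepsilon\le1/4$. Take independent uniform signs $\sigma_i$. Let $P_i$ produce the point $i$, with label 1 having probability $1/2+\sigma_i\gamma$. A successful output determines all the signs.

Let $L_i$ be the log-likelihood ratio of $\sigma_i=1$ against $\sigma_i=-1$ at the end of the run. Given the transcript, the signs are independent, and any guess of $\sigma_i$ is wrong with probability at least $(1+e^{|L_i|})^{-1}$.

By Markov's inequality, with probability at least $1/2$ the conditional probability of failure is at most $2\delta$. On this event $\sum_ie^{-|L_i|}\le8\delta$, so Jensen's inequality gives $\sum_i|L_i|\ge k\log(k/(8\delta))$.

Each example from $P_i$ increases $\sigma_iL_i$ by at most $16\gamma^2$ in conditional expectation. Also $t\tanh(t/2)\ge t-1$ for $t\ge0$. For a learner that uses at most $n$ examples, we obtain

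$$16\gamma^2n\ge\mathbb E\sum_i\sigma_iL_i=\mathbb E\sum_i|L_i|\tanh\frac{|L_i|}2\ge\frac k2\log\frac k{8e\delta}\ge\frac k8\log\frac k\delta,$$

where the last step uses $k/\delta\ge64$. $\square$

**PROOF OF COROLLARY 2.** Take the random instance from the proof of Theorem 2 with $\gamma=1/2$. Then $m\ge c\log k$ and $n_1=\lfloor r/8\rfloor$. That proof shows that $3mn_1/8$ examples are needed to achieve $\rho(\hat f)\le1/4$ with probability $3/4$.

Let $\tilde P_i$ be $P_i$ with the label replaced by $h(x)$. The two distributions are within $2^{-r-1}$ in total variation. Add a point $\star$ to $S$ on which all classifiers vanish, and consider the realizable instance

$$8\varepsilon\tilde P_i+(1-8\varepsilon)\delta_{(\star,0)},\qquad i=1,\ldots,k.$$

Suppose that a learner for realizable instances uses $n$ examples, and put $n':=128\varepsilon n$. If $n'>mr$, there is nothing to prove. Otherwise simulate the learner as follows. Answer a request for index $i$ with an example from $P_i$ with probability $8\varepsilon$, and with $(\star,0)$ otherwise. Abort if more than $n'$ examples from the $P_i$ are needed.

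An abort has probability at most $1/16$ by Markov's inequality. Replacing $\tilde P_i$ by $P_i$ changes the law of the simulation by at most $mr2^{-r-1}\le1/16$ in total variation. Hence, with probability at least $3/4$, the output has risk at most $1/8+2^{-r-1}\le1/4$ under every $P_i$. It follows that $n'\ge3mn_1/8\ge c\,d\log k$. $\square$
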